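# On the Morava K-theory of finite groups at large heights

Claude

*Autonomous unpublished manuscript*

## *Abstract*

We show that the Morava K-theory of an arbitrary finite group stabilizes in the height. If a Sylow $p$-subgroup of $G$ has order $p^k$ and $h\ge k/2+3$, then the $K(h)$-cohomology of the centralizers in $G$ determines the even and odd dimensions of $K(n)^*(BG)$ for all $n\ge h$. Both dimensions are polynomials in $p^n$ in this range. There are versions for orbifolds and compact Lie groups. For $V$ elementary abelian and $n>\dim V$, the $GL(V)$-module $K(n+1)^*(BV)$ is, after forgetting the grading, the tensor product of $K(n)^*(BV)$ with a permutation module.

## 1. *Introduction*

Let $p$ be a prime and $G$ a finite group. Ravenel [18] showed that $K(n)^*(BG)$ is finite-dimensional, and Kuhn [14] found its dimension when $G$ has abelian Sylow $p$-subgroups. For general $G$, Hopkins, Kuhn and Ravenel [7] computed the *difference* between the even and odd dimensions. It is the number of conjugacy classes of homomorphisms $\mathbf Z_p^n\to G$, which is a polynomial in $p^n$.

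The odd part was conjectured to vanish, and this would have determined both dimensions. Kono and Yagita [11] made a related conjecture on the Brown–Peterson cohomology of compact Lie groups. However, Kriz [12] found a group with odd classes at height two, and Kriz and Lee [13] found examples for all odd primes and all $n\ge2$. As far as we know, there has since been no general description of how the two dimensions separately depend on $n$.

The same difficulty appears for an elementary abelian group $V$. As a $GL(V)$-module, $K(n)^*(BV)$ has the Brauer character of a permutation module [14]. Leary and Schuster [15] showed that it need not be one, even for a Sylow subgroup of $GL(V)$.

We prove that in both settings nothing new happens above an explicit height. From there on, the passage from one height to the next is exactly what character theory predicts.

**Definition.** Write $b_n^0(Y)$ and $b_n^1(Y)$ for the dimensions over $K(n)^*$ of the even and odd parts of $K(n)^*(Y)$. Let $E_n$ be the Morava E-theory of the height $n$ Honda formal group over $\mathbf F_p$, so that $\pi_0E_n=\mathbf Z_p[[u_1,\dots,u_{n-1}]]$. Put $u_0=p$ and $I_j=(u_0,\dots,u_{j-1})$. For a Borel construction $Y=X_{hG}$, put
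$$\mathcal L^jY=\Big(\coprod_{\alpha:\mathbf Z_p^j\to G}X^{\operatorname{im}\alpha}\Big)_{hG}.$$
Suppose that a Sylow $p$-subgroup of $G$ has order $p^k$, and that its smallest faithful complex representation has dimension $r$. Put
$$w(G)=\min\Big\{r^2,\ \sum_{i=1}^kp^{\lfloor (i-1)/2\rfloor}\Big\}.$$

**Theorem 1.1.** *Let $G$ be a finite group with Sylow $p$-subgroups of order $p^k>1$, and let $h\ge k/2+3$ be an integer.*

*(a) For all $n\ge h$, $(E_n/I_h)^*(BG)$ is a free $E_n^*/I_h$-module.*

*(b) For all $n\ge h$ and $i=0,1$,*
$$b_n^i(BG)=\sum_{[\alpha]}b_h^i\big(BC_G(\operatorname{im}\alpha)\big),$$
*where the sum is over the conjugacy classes of homomorphisms $\alpha:\mathbf Z_p^{n-h}\to G$.*

*(c) There are rational polynomials $f_0,f_1$ with $b_n^i(BG)=f_i(p^n)$ for all $n\ge h$. If the largest abelian $p$-subgroups of $G$ have order $p^a$, then $\deg f_0=a$ and $\deg f_1<a$.*

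*(d) If $K(n)^*(BG)$ is concentrated in even degrees for one $n\ge h+\operatorname{rank}_pG$, then it is so for all $n\geq 1$.*

By (c), the odd classes form a proportion $O(p^{-n})$ of $K(n)^*(BG)$. Thus the evenness conjecture holds asymptotically for every group. Part (d) may be compared with a theorem of Ravenel, Wilson and Yagita [20], which applies to general spaces but needs evenness at infinitely many heights.

Theorem 1.1 follows from a statement about orbifolds.

**Theorem 1.2.** *Let a finite group $G$ act on an almost complex manifold $X$ of complex dimension at most $m$, preserving the structure. Assume that $X$ is $G$-homotopy equivalent to a finite $G$-complex, and put $Y=X_{hG}$. If*
$$p^h>w(G)+m+2h+3,$$
*then for all $n\ge h$ the module $(E_n/I_h)^*(Y)$ is free, and*
$$b_n^i(Y)=b_h^i(\mathcal L^{n-h}Y)\qquad(i=0,1).$$
*In this range $b^0_n(Y)$ and $b^1_n(Y)$ are polynomials in $p^n$.*

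Every finite $G$-complex has such a model, namely an open regular neighbourhood in a complex representation. So $b^0_n(B\Gamma)$ and $b_n^1(B\Gamma)$ are eventually polynomial in $p^n$ for every virtually torsion-free group $\Gamma$ with a cocompact classifying space for proper actions. This covers arithmetic groups and mapping class groups. For their chromatic Euler characteristics, see [6].

Let $P(h)=BP/I_h$. The flatness predicted by Kono and Yagita holds once $BP$ is replaced by a suitable $P(h)$.

**Theorem 1.3.** *Let $G$ be a closed subgroup of $U(r)$, and suppose that $p^h>r^2+2h+3$. Then $v_h,v_{h+1},\dots$ is a regular sequence on $P(h)^*(BG)$; that is, this module is Landweber flat. Moreover $P(n)^*(BG)=P(h)^*(BG)/I_n$ for all $n\ge h$.*

Put $\overline K_n(V)=K(n)^*(BV)/(v_n-1)$, regarded as an ungraded $\mathbf F_p[GL(V)]$-module.

**Theorem 1.4.** *Let $V$ be an $\mathbf F_p$-vector space of dimension $d\geq 1$. Put $h=d$ if $p$ is odd, and $h=d+1$ if $p=2$. For all $n\ge h$ there is an isomorphism of $GL(V)$-modules*
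$$\overline K_n(V)\cong\overline K_h(V)\otimes\mathbf F_p[V^{n-h}].$$

Finally, the stable range has to depend on the group.

**Theorem 1.5.** *For every $p$ and every $h\ge1$ there is a $p$-group of class two for which the conclusions of 1.1(a) and 1.1(b) fail for all large $n$.*

The main proof runs as follows. Stapleton's transchromatic characters [21] reduce Theorem 1.2 to showing that $(E_{n+1}/I_n)^*(Y)$ is torsion-free over $\mathbf F_p[[u_n]]$. This ring maps to a certain valuation ring in two ways, the second being a power operation. The two images of $u_n$ have valuations $(p-1)p^n$ and $p-1$. The first map governs torsion for $Y\times BC_p$, and the second governs torsion for the cyclic power of $Y$. The diagonal compares the two, with an error much smaller than $p^n$. This leaves no room for torsion.

The valuation ring, the two valuations and the use of cyclic powers of $E/I_n$ come from Hahn's work on Bousfield classes of ring spectra [5]. Comparing a space with its cyclic power through an Euler class goes back to Quillen [17]. The argument also resembles the use of Frobenius to bound torsion in Breuil–Kisin cohomology [16].

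Section 2 collects preliminaries. Section 3 bounds the torsion in cyclic powers, and Section 4 studies the diagonal. Theorems 1.1–1.3 are proved in Section 5, Theorem 1.4 in Section 6, and Theorem 1.5 in Section 7. Section 8 discusses the bounds.

## 2. *Preliminaries*

At first let $E=E_n$, and let $Y=X_{hG}$ with $X$ a finite $G$-complex. Tensor products of $E$-modules are taken over $E$, and $E/I_j=\bigotimes_{i<j}E/u_i$. This quotient admits an associative $E$-algebra structure [2].

Since $K(n)^*(Y)$ is finite-dimensional, the $E$-module $L_{K(n)}(E\wedge Y_+)$ is perfect [8, §8]. Hence its dual $E^Y$ is perfect, and $E^{Y^p}\simeq(E^Y)^{\otimes p}$. The ring $E^0(Y)$ is finite over $E^0$, so it is a product of local rings. An idempotent vanishing at every point vanishes on every finite skeleton, and is therefore zero. So the residue fields of $E^0(Y)$ are obtained by restricting to points of $Y$.

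For $1\le j\le n$, put $H_j=(E/I_j)^*(Y)$. Let $r_j^i$ be the rank of $H_j^i$ over the domain $E^0/I_j$.

**Proposition 2.1.** *We have $r_j^i=b_j^i(\mathcal L^{n-j}Y)$.*

*Proof.* This is clear for $j=n$. For $j<n$, let $L=L_{K(j)}E$ and $\Lambda=(\mathbf Z/p^c)^{n-j}$ with $c$ large. Stapleton [21] constructs a ring $C_j$, flat over $L^0$ and $E^0$, such that $C_j/I_j$ is faithfully flat over $(E^0/I_j)[u_j^{-1}]$. His theorem says that the character map
$$E^*(Y)\to E^0(B\Lambda)\otimes_{E^0}E^*(\mathcal L^{n-j}Y)\to C_j\otimes_{L^0}L^*(\mathcal L^{n-j}Y)$$
becomes an isomorphism on extending scalars to $C_j$. The first arrow is induced by evaluation $B\Lambda\times\mathcal L^{n-j}Y\to Y$.

This map is defined, naturally, with coefficients in any perfect $E$-module. Flatness and the five lemma therefore give
$$C_j\otimes_{E^0}H_j\cong C_j\otimes_{L^0}(L/I_j)^*(\mathcal L^{n-j}Y).\tag{2.1}$$
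By Landweber exactness and the freeness of $v_j^{-1}P(j)$-homology [9], the $L/I_j$-cohomology on the right is free, with the same even and odd ranks as the $K(j)$-cohomology. Now compare ranks. ∎

**Lemma 2.2.** *We have $r_j^i\le r_{j+1}^i$. The module $H_h$ is free if and only if $r_h^i=r_n^i$ for $i=0,1$.*

*Proof.* There are exact sequences
$$0\to H_j^i/u_j\to H_{j+1}^i\to\ker(u_j\mid H_j^{i+1})\to0.$$
Localize at the prime $(u_j)$ of $E^0/I_j$. This gives $r_{j+1}^i=r_j^i+c_j$, where $c_j$ is the number of cyclic torsion summands in the localization of $H_j^0\oplus H_j^1$. If $H_h$ is free, then so are all later $H_j$, and these $c_j$ vanish.

Conversely, suppose that $c_j=0$ for $h\le j<n$. Assume by downward induction that $H_{j+1}$ is free, and let $N$ be the $u_j$-power torsion of $H_j$. Then $N/u_jN$ has rank zero over $E^0/I_{j+1}$ and embeds in $H_{j+1}$. Hence $N=0$. So $u_j$ is regular on $H_j$ with free quotient, and $H_j$ is free. ∎

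We shall also use the following consequence of the splitting theorem of Barthel and Stapleton [3, §3.1].

**Lemma 2.3.** *A nonzero class in the $P(h)$-cohomology of a space has nonzero image in $E_n/I_h$-cohomology for all large $n$.*

Indeed, they show that $P(h)\to\prod_nL_{K(n)}E(h,n)$ is split injective, where the product is over any infinite set of integers $n>h$. The $n$th factor is a summand of $E_n/I_h$.

From here to the end of Section 6, we use the notation
$$E=E_{n+1},\qquad R=E/I_n,\qquad u=u_n,\qquad R^0=\mathbf F_p[[u]],\qquad \nu=(p-1)p^n,$$
where $n\geq 1$. Euler classes are normalized to have degree zero. Let $C$ be cyclic of order $p$, with faithful character $\lambda$. Put $\bar\lambda=\lambda\oplus\dots\oplus\lambda^{p-1}$ and $z=e(\lambda)$. Then $E^0(BC)=E^0[[z]]/[p](z)$, and $e(\lambda^l)$ is a unit multiple of $z$ for $0<l<p$.

Modulo $I_n$ we have $[p](z)=z^{p^n}g(z)$. Here $g(0)=u$, and $g$ is a unit times $z^\nu$ modulo $u$. Hence
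$$D=R^0[[z]]/g(z)$$
is a discrete valuation ring with uniformizer $z$. It is free over $R^0$ through the obvious map $s:R^0\to D$, and $s(u)$ has valuation $\nu$. The transfer class $[p](z)/z$ vanishes in $D$. So the total power operation $E^0\to E^0(BC)$ induces a ring homomorphism $t:E^0\to D$.

**Lemma 2.4** (Hahn [5]). *The map $t$ kills $I_n$, and $t(u)$ has valuation $p-1$.*

*Proof.* Let $F$ be the formal group law of $E$. By [1], the power operation on $\mathbf CP^\infty$ gives a homomorphism $f:s^*F\to t^*F$ which is a unit multiple of $\prod_{l=0}^{p-1}(x+_F[l](z))$. Thus $\omega=f'(0)$ has valuation $p-1$.

Compare lowest terms in $f\circ s^*[p]=t^*[p]\circ f$. This shows that $t^*[p]$ begins with $s(u)\omega^{1-p^n}x^{p^n}$. So $t(I_n)=0$, and $t(u)$ has valuation $\nu-(p-1)(p^n-1)=p-1$. ∎

For an $R^0$-module $N$, write $s^*N$ and $t^*N$ for its two extensions of scalars to $D$. Both functors are exact.

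**Lemma 2.5.** *Let $A$ be a commutative $E^0$-algebra, and let $N\neq0$ be an $A$-module of finite order killed by $I_n$. Let $\epsilon$ be minimal with $u^\epsilon N=0$. Let $e\in A\otimes_{E^0}D$ be an element whose image in $\kappa\otimes_{E^0}D$ divides $z^a$ for each residue field $\kappa$ of $A$. If $ez^{b+(p-1)\epsilon}$ annihilates $s^*N$, then*
$$a+b+p-1\ge\nu .$$

*Proof.* Put $N'=u^{\epsilon-1}N$, so that $s^*N'=z^{\nu(\epsilon-1)}s^*N$. Since $\nu\ge p-1$, the element $ez^{b+p-1}$ annihilates $s^*N'$. It therefore annihilates $s^*\kappa=\kappa[z]/z^\nu$ for any simple quotient $\kappa$ of $N'$. ∎

## 3. *Cyclic powers*

Let $\mathcal C$ be the symmetric monoidal stable $\infty$-category of $E$-modules with $C$-action. Its unit $\mathbf 1$ has endomorphism ring $E^0(BC)$. Write $\Phi M=M^{\otimes p}\in\mathcal C$, with the cyclic action. The functor $\Phi$ is symmetric monoidal, and on $E^0=\operatorname{End}(E)$ it is the total power operation. The element $z$ acts as zero on objects induced from the trivial group.

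Lift $g$ to $\tilde g\in E^0[[z]]$, and define
$$T=\mathbf 1/u_0\otimes\dots\otimes\mathbf 1/u_{n-1}\otimes\mathbf 1/\tilde g,\qquad \mathcal H(A)=\pi_*(T\otimes A)^{hC}\quad(A\in\mathcal C).$$
Each factor $\mathbf 1/c$ of $T$ is obtained by base change from $E^{BS^1}/c$. This module has even homotopy, so multiplication by $c$ on it is null. Hence $E^0(BC)$ acts on the object $T$ through $D$, and $\mathcal H(A)$ is a $D$-module.

Let $\tau(A)\le\infty$ be the least $b$ such that $z^b$ kills the torsion submodule of $\mathcal H(A)$. Both the kernel and the cokernel of $g$ on $R^0[[z]]/(z^{p^n}g)$ are isomorphic to $D$. So $\tau(\mathbf 1)=0$. Directly from the definition,
$$\tau(A)\le\tau(A')+c\quad\text{if }z^c\cdot\mathrm{id}_{T\otimes A}\text{ factors through }T\otimes A'.\tag{3.1}$$

Call a map $A\to A'$ a *$c$-equivalence* if $z^c$ is null on its fibre. In that case $z^c$ on either object factors through the other. Therefore $|\tau(A\otimes B)-\tau(A'\otimes B)|\le c$ for all $B$, in the sense that each term is at most the other plus $c$.

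**Lemma 3.1.** *For a cofibre sequence $M'\to M\to M''$ of $E$-modules, the natural map $\operatorname{cofib}(\Phi M'\to\Phi M)\to\Phi M''$ is a $(p-1)$-equivalence.*

*Proof.* The two-step filtration of $M$ gives an equivariant filtration of $\Phi M$ with layers numbered $0,\dots,p$. Layer $j$ is the sum, over the $j$-element subsets of $\mathbf Z/p$, of the tensor products with $M''$ in those positions and $M'$ elsewhere. The outer layers are $\Phi M'$ and $\Phi M''$. The other $p-1$ layers are induced, so each is killed by $z$. These are the layers of the fibre in question. ∎

**Proposition 3.2.** *Let $M$ be a perfect $E$-module such that $u^\epsilon$ kills the torsion of $\pi_*(R\otimes M)$. Then*
$$\tau(\Phi M)\le(p-1)(2n+1+\epsilon).$$

*Proof.* For $i<n$, Lemma 3.1 gives a $(p-1)$-equivalence $\mathbf 1/\Phi(u_i)\to\Phi(E/u_i)$. By Lemma 2.4, $\Phi(u_i)$ is null on $T$, so $T\otimes\mathbf 1/\Phi(u_i)\simeq T\oplus\Sigma T$. Treating the $n$ factors of $\Phi R$ in turn gives
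$$|\tau(\Phi R\otimes B)-\tau(B)|\le n(p-1)\quad\text{for all }B.\tag{3.2}$$

Next let $F$ be a finite sum of copies of $E$ and $\Sigma E$. Then $\Phi F$ is a sum of induced objects and copies of $\mathbf 1$ and $\Phi(\Sigma E)$. Lemma 3.1 gives a $(p-1)$-equivalence $\Sigma\mathbf 1\to\Phi(\Sigma E)$. Hence
$$\tau(\Phi F)\le p-1.\tag{3.3}$$

The ring $\pi_*R$ is a graded principal ideal domain, so $R$-modules are determined by their homotopy. Thus $R\otimes M$ is the sum of some $R\otimes F$ and shifts of modules $R\otimes E/u^j$ with $j\le\epsilon$. Multiplication by $u^j$ is null on $E/u^j$. So the $E$-module map $u^\epsilon\cdot\mathrm{id}_{R\otimes M}$ factors through $R\otimes F$.

Apply $\Phi$ and tensor with $T$. On $T$, the element $\Phi(u)^\epsilon$ acts as a unit times $z^{(p-1)\epsilon}$. By (3.1),
$$\tau(\Phi R\otimes\Phi M)\le\tau(\Phi R\otimes\Phi F)+(p-1)\epsilon.$$
Now use (3.2) on both sides, and then (3.3). ∎

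## 4. *The diagonal subgroup*

Let $S$ be a finite $p$-group. Put $W=S^p\rtimes C$, and let $\Delta=S\times C$ be the diagonal subgroup of $W$. We shall construct classes that isolate the trivial double coset in $\Delta\backslash W/\Delta$.

**Definition.** A *separating system of degree $a$* for $S$ is a finite family of pairs $(x_j,y_j)$ in $E^0(B\Delta)$ with the following two properties.

(i) Let $\pi:\Gamma\to C$ be a surjection of finite groups, and let $f\ne f'$ be homomorphisms $\Gamma\to S$ that agree on $\ker\pi$. Then
$$\sum_j(f,\pi)^*x_j\cdot(f',\pi)^*y_j=0.$$

(ii) The class $e_S=\sum_jx_jy_j$ restricts to a unit times $z^a$ in $E^0(BC)$.

**Lemma 4.1.** *(a) Let $S=S_0>\dots>S_k=1$ be a central series with factors of order $p$. Let $\rho_i$ be a representation of $S/S_i$ on which $S_{i-1}/S_i$ acts through a nontrivial scalar character. Then $S$ has a separating system of degree $(p-1)\sum_i\dim\rho_i$, whose members are polynomials in the classes $e(\rho_i\otimes\lambda^l)$.*

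*(b) If $S$ has a faithful representation $\rho$ of dimension $r$, then it has a separating system of degree $(p-1)r^2$.*

*(c) Every $S$ has a separating system of degree at most $(p-1)w(S)$.*

*Proof.* (a) Define the pairs by expanding
$$\sum_jx_j\otimes y_j=\prod_{i=1}^k\prod_{l=1}^{p-1}\big(e(\rho_i\otimes\lambda^l)\otimes1-1\otimes e(\rho_i)\big).$$
Property (ii) is clear. Given $f$ and $f'$ as in (i), let $i$ be minimal such that they differ modulo $S_i$. Modulo $S_i$ they differ by a nontrivial homomorphism from $\Gamma$ to the central subgroup $S_{i-1}/S_i$, and this homomorphism factors through $\pi$. So $f'^*\rho_i\cong f^*\rho_i\otimes\pi^*\lambda^l$ for some $0<l<p$, and the corresponding factor vanishes.

(b) Consider the Euler class of the representation $\operatorname{Hom}(\rho,\rho)\otimes\bar\lambda$ of $S\times S\times C$. It is a power series in $z$ and the Chern classes of the two copies of $\rho$. These classes are topologically nilpotent in finite $E^0$-algebras. So the series converges in $E^0(BS)\otimes E^0(BS)\otimes E^0(BC)$, and gives a finite family of pairs. Property (ii) is clear.

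For (i), the identity matrix in $\operatorname{Hom}(f^*\rho,f'^*\rho)$ is fixed by $\ker\pi$ but not by $\Gamma$. Hence this representation contains a nontrivial character of $C$. Its tensor product with $\bar\lambda$ has a nonzero fixed vector, and so has Euler class zero.

(c) In (a), choose each $\rho_i$ irreducible. Then $\dim\rho_i$ is a power of $p$ whose square is at most $p^{i-1}$. Combine this with (b). ∎

For $A\in\mathcal C$, a $W$-space $Z$ and a subgroup $B\le W$, put $A_B(Z)=\pi_*F(Z_+,A)^{hB}$. Here $B$ acts on $A$ through $C$. These groups are $E^0(BB)$-modules, with the usual restrictions and transfers.

**Lemma 4.2.** *For any separating system and any $y\in A_\Delta(Z)$,*
$$z\sum_jx_j\operatorname{res}^W_\Delta\operatorname{tr}_\Delta^W(y_jy)=z\,e_S\,y.$$

*Proof.* Choose double coset representatives $v=(v_i)_{i\in\mathbf Z/p}\in S^p$ with $v_0=1$. Put $\Gamma_v=\Delta\cap v\Delta v^{-1}$. Write $(f,\pi)$ for the inclusion $\Gamma_v\to\Delta$, and $(f',\pi)$ for the map $\gamma\mapsto v^{-1}\gamma v$. By the double coset and projection formulas, the left side is
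$$\sum_v\operatorname{tr}_{\Gamma_v}^\Delta\Big(\pi^*z\cdot\sum_j(f,\pi)^*x_j\,(f',\pi)^*y_j\cdot{}^vy\Big),$$
where ${}^vy$ is the conjugate of $y$ restricted to $\Gamma_v$. The term with $v=1$ is $ze_Sy$. The terms for which $\pi$ is trivial vanish.

In each remaining term, $v\ne1$ and $\pi$ is onto. If $\pi(\gamma)$ shifts the coordinates by $l$, then
$$f'(\gamma)=v_i^{-1}f(\gamma)v_{i-l}\quad\text{for all }i.$$
Taking $l=i=0$ shows that $f=f'$ on $\ker\pi$. Taking $l=1$ gives $v_i=f(\gamma)^if'(\gamma)^{-i}$, so $f\ne f'$. The term therefore vanishes by (i). ∎

## 5. *The stable range*

**Proposition 5.1.** *Let $G$, $X$, $m$ and $Y$ be as in Theorem 1.2. If $p^n>w(G)+m+2n+3$, then $(E_{n+1}/I_n)^*(Y)$ is torsion-free over $\mathbf F_p[[u]]$.*

*Proof.* By transfer we may replace $G$ by a Sylow $p$-subgroup $S$. Put $M=E^Y$ and $H=R^*(Y)$. Let $N$ be the torsion submodule of $H^0\oplus H^1$. Suppose that $N\ne0$, and let $\epsilon$ be minimal with $u^\epsilon N=0$.

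Let $C$ act trivially on $X$. The cokernel of $g$ on $R^*(Y\times BC)=H\otimes_{E^0}E^0(BC)$ is $s^*H$. So the cofibre sequence defining $T$ gives an $E^0(Y\times BC)$-linear injection
$$s^*H\hookrightarrow T_\Delta(X).$$
It takes $s^*N$ into the torsion submodule.

On the other hand $T$ is dualizable, so the Künneth equivalence gives $T_W(X^p)\cong\mathcal H(\Phi M)$. By Proposition 3.2, the torsion of this module is killed by $z^{(p-1)(2n+1+\epsilon)}$.

The diagonal $\delta:X\to X^p$ is a closed $\Delta$-equivariant embedding with complex normal bundle $TX\otimes\bar\lambda$. It has a Gysin map $\delta_!$, and $\delta^*\delta_!$ is multiplication by $e(TX\otimes\bar\lambda)$. Choose a separating system as in Lemma 4.1(c), and put
$$e=z\cdot e_S\cdot e(TX\otimes\bar\lambda)\in E^0(Y)\otimes_{E^0}E^0(BC).$$
For $y\in T_\Delta(X)$, apply Lemma 4.2 to $\delta_!y$ and then restrict along $\delta$. This gives
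$$ey=z\sum_jx_j\,\delta^*\operatorname{res}^W_\Delta\operatorname{tr}_\Delta^W(y_j\,\delta_!y).$$
All these maps are $D$-linear. So if $y$ is torsion, each transfer on the right is a torsion element of $T_W(X^p)$. It follows that $ez^{(p-1)(2n+1+\epsilon)}$ annihilates $s^*N$.

At each point of $Y$, the class $e$ restricts to a divisor of $z^a$, where $a=1+(p-1)(w(G)+m)$. Lemma 2.5, with $A=E^0(Y)$, gives
$$1+(p-1)\big(w(G)+m+2n+2\big)\ge(p-1)p^n.$$
This contradicts the hypothesis. ∎

*Proof of 1.2.* The inequality assumed for $h$ also holds for every $j\ge h$. Each $\mathcal L^lY$ is the Borel construction of a $G$-manifold satisfying the same hypotheses as $X$. So Propositions 5.1 and 2.1, with Lemma 2.2, give
$$b_{j+1}^i(\mathcal L^lY)=b_j^i(\mathcal L^{l+1}Y)\qquad(j\ge h,\ l\ge0).$$
Iterating gives $b_n^i(Y)=b_h^i(\mathcal L^{n-h}Y)$. Freeness of $(E_n/I_h)^*(Y)$ now follows from Proposition 2.1 and Lemma 2.2.

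Group the homomorphisms $\mathbf Z_p^{n-h}\to G$ according to their images. Möbius inversion gives
$$b_n^i(Y)=\sum_A\frac{b_h^i\big((X^A)_{hC_G(A)}\big)}{|G:C_G(A)|}\sum_{B\le A}\mu(B,A)\,|B|^{n-h},\tag{5.1}$$
where $A$ runs over the abelian $p$-subgroups of $G$. This is a polynomial in $p^n$. ∎

*Proof of 1.1.* Summing the geometric series gives $w(G)\le3p^{k/2}-2\le\frac38p^h-2$. Also $h\ge4$, so $\frac58p^h>2h+1$. Thus Theorem 1.2 applies with $X$ a point. This proves (a), (b) and the existence of $f_0$ and $f_1$.

A nonzero term of (5.1) has degree $\log_p|A|$ and positive leading coefficient. For $i=0$ all the terms are nonzero. If $|A|=p^a$, then $A$ is a Sylow subgroup of $C_G(A)$, so $b_h^1(BC_G(A))=0$. This proves (c).

For (d), every abelian $p$-subgroup $A$ is a quotient of $\mathbf Z_p^{n-h}$. So (b) forces $b_h^1(BC_G(A))=0$ for all $A$, and then gives evenness at all heights at least $h$. For $j<h$, Proposition 2.1 and Lemma 2.2 give
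$$b_j^1(BG)\le b_j^1(\mathcal L^{h-j}BG)\le b_h^1(BG)=0.\qquad∎$$

*Proof of 1.3.* By the cofibre sequences relating $P(j)$ and $P(j+1)$, it suffices to show that $v_j$ is injective on $P(j)^*(BG)$ for each $j\ge h$.

Every finite $p$-subgroup $S\le G$ has $w(S)\le r^2$. By Theorem 1.2, $u_j$ is injective on $(E_n/I_j)^*(BS)$ for all $n>j$. By Lemma 2.3, $v_j$ is injective on $P(j)^*(BS)$.

Let $N_p$ be the inverse image, in the normalizer of a maximal torus, of a Sylow $p$-subgroup of the Weyl group. The Euler characteristic of $G/N_p$ is prime to $p$, so $P(j)^*(BG)$ embeds in $P(j)^*(BN_p)$ by transfer. There is an increasing sequence of finite $p$-subgroups $S_l\le N_p$ such that $\operatorname{hocolim}BS_l\to BN_p$ is a mod $p$ homology equivalence [4]. The groups $P(j)^i(BS_l)$ are profinite, so there is no $\lim^1$ term, and
$$P(j)^*(BN_p)=\lim_lP(j)^*(BS_l).$$
Multiplication by $v_j$ is injective on this limit. ∎

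## 6. *When the group is elementary abelian*

Put $H=R^0(BV)$. This is a finite free $R^0$-module with a $GL(V)$-action, and $H/u=\overline K_{n+1}(V)$. Let $U$ be the Sylow $p$-subgroup of $GL(V)$ preserving a complete flag $V=V_0>\dots>V_d=0$.

**Proposition 6.1.** *Suppose that $(p-1)(p^n-1)>p^d-1$. For every finite $\mathbf F_p[GL(V)]$-module $L$, the $R^0$-module $H^1(GL(V);\operatorname{Hom}(L,H))$ is torsion-free.*

*Proof.* Use Section 4 with $S=V$. Let $\rho_i$ be the sum of the $p^{i-1}$ characters of $V/V_i$ extending a fixed nontrivial character of $V_{i-1}/V_i$. Its isomorphism class is $U$-invariant. So Lemma 4.1(a) gives a separating system of degree $p^d-1$ in which every $x_j$ and $y_j$ is $U$-invariant.

The module $E^{BV}$ is free on generators of degree zero. Hence $E^0(BW)$ is the sum of a free $E^0(BC)$-module on their cyclic powers and a module killed by $z$. Cyclic powers are additive modulo transfers from $V^p$, and these transfers are killed by $z$. So the cyclic power induces a $GL(V)$-isomorphism
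$$t^*H\cong\big(E^0(BW)\otimes_{E^0(BC)}D\big)/\text{torsion}.$$
Also $E^0(B\Delta)\otimes_{E^0(BC)}D=s^*H$, which is torsion-free.

Apply Lemma 4.2 with $A=\mathbf 1$ and $Z$ a point, and cancel $z$. It shows that multiplication by $e_S$ on $s^*H$ factors through a finite sum of copies of $t^*H$, by maps of $D[U]$-modules.

Let $N$ be the torsion of $H^1(U;\operatorname{Hom}(L,H))$, and let $\epsilon$ be minimal with $u^\epsilon N=0$. Group cohomology commutes with both $s^*$ and $t^*$. So multiplication by $e_S$ on $s^*N$ factors through copies of $t^*N$, and these are killed by $z^{(p-1)\epsilon}$.

The ring $H^U$ is local, and $e_S\in H^U\otimes D$. If $N\ne0$, Lemma 2.5 gives $p^d-1+p-1\ge\nu$, contrary to hypothesis. So $N=0$. Restriction from $GL(V)$ to $U$ is injective, and the result follows. ∎

*Proof of 1.4.* The hypothesis of Proposition 6.1 holds for all $n\ge h$. Let $\Omega$ be an algebraic closure of $\mathbf F_p((u))$.

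The spectrum of $H$ is $\operatorname{Hom}(V^*,\mathbf G[p])$, where $\mathbf G$ is the $p$-divisible group of $E$ restricted to $R^0$. Over $\Omega$, this $p$-divisible group is the product of $\mathbf Q_p/\mathbf Z_p$ and the Honda group of height $n$. Hence there is a $GL(V)$-isomorphism
$$H\otimes_{R^0}\Omega\cong\overline K_n(V)\otimes\mathbf F_p[V]\otimes\Omega .$$

By Proposition 6.1, $\operatorname{Hom}_{GL(V)}(L,H/u)$ is the reduction of the free $R^0$-module $\operatorname{Hom}_{GL(V)}(L,H)$. Computing the rank over $\Omega$ gives
$$\dim\operatorname{Hom}_{GL(V)}\big(L,\overline K_{n+1}(V)\big)=\dim\operatorname{Hom}_{GL(V)}\big(L,\overline K_n(V)\otimes\mathbf F_p[V]\big)$$
for every finite $L$. By induction on $|L|$, the two modules also receive equally many injections from each $L$. So they are isomorphic. The theorem follows by induction on $n$. ∎

## 7. *Groups that stabilize late*

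Fix $h\ge1$, and put
$$m=h+1,\qquad \delta=2(1+p+\dots+p^{m-1}),\qquad \ell=2\delta+3,\qquad q=p^{m\ell}.$$
Let $G$ be the set $\mathbf F_q^4$ with product
$$(x,y,c,d)(x',y',c',d')=(x+x',\ y+y',\ c+c'+xy',\ d+d'+x^py').$$
It has class two and centre $Z=\{x=y=0\}$.

Call $\theta\in H^m(G;\mathbf F_p)$ *mixed* if it is a product of $m$ degree one classes inflated from $G/Z$, one of which depends only on $x$ and another only on $y$.

**Lemma 7.1.** *A mixed class restricts to zero on $C_G(\gamma)$ for each $\gamma\notin Z$.*

*Proof.* Let $\gamma$ have image $(x,y)$ in $G/Z$. An element with image $(x',y')$ commutes with $\gamma$ exactly when $xy'=x'y$ and $x^py'=x'^py$. If $y=0$, this forces $y'=0$. If $x=0$, it forces $x'=0$. In either case one factor of $\theta$ vanishes on $C_G(\gamma)$.

If $xy\ne0$, then $C_G(\gamma)=\langle\gamma\rangle Z$. All the factors of $\theta$ restrict to multiples of one class $\alpha$ which is trivial on $Z$. For odd $p$ we have $\alpha^2=0$. For $p=2$ the element $\gamma$ has order four, so $\alpha$ lifts to $\mathbf Z/4$, and again $\alpha^2=0$. ∎

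Let $Q_i$ denote the Milnor primitives.

**Lemma 7.2.** *Some mixed class $\theta$ has $Q_{m-1}\cdots Q_0\theta\ne0$.*

*Proof.* Extend the coefficients to $\mathbf F_q$, and extend the $Q_i$ linearly. An element $a\in\mathbf F_q^\times$ acts on $G$ by $(x,y,c,d)\mapsto(ax,ay,a^2c,a^{p+1}d)$. So the spectral sequence
$$H^*(G/Z;\mathbf F_q)\otimes H^*(Z;\mathbf F_q)\Rightarrow H^*(G;\mathbf F_q)$$
splits by weights in $\mathbf Z/(q-1)$.

The $E_2$-term has a basis of monomials in the degree one classes $x^{p^j},y^{p^j},c^{p^j},d^{p^j}$, for $j\in\mathbf Z/m\ell$, and also in their Bocksteins if $p$ is odd. Here the symbols denote homomorphisms to $\mathbf F_q$. The respective weights are $p^j$, $p^j$, $2p^j$ and $p^j+p^{j+1}$.

Put $w_l=p^{l\ell}$ for $0\le l<m$, and $w=\sum w_l$. Consider a monomial of weight $w$ and degree at most $\delta+1$. Its factors express $w$ as a sum of at most $\ell-1$ powers of $p$. Repeatedly replace $p$ equal powers by the next power, reading exponents cyclically. By uniqueness of base $p$ digits, this process ends with the $w_l$.

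Each term is carried at most $\ell-2$ times. So the original terms contributing to $w_l$ have exponents in
$$J_l=\{(l-1)\ell+2,\dots,l\ell\}.$$
The sets $J_l$ are disjoint and pairwise non-adjacent, so each generator in the monomial belongs to just one of them. The same argument shows that a monomial of weight $w_l$ and degree at most $\delta+1$ involves only generators belonging to $J_l$.

Multiplication gives a map from the tensor product of the weight $w_l$ summands of the spectral sequence to the weight $w$ summand. We have shown that it is bijective on $E_2$ in total degrees at most $\delta+1$. Hence
$$\bigotimes_lH^*(G;\mathbf F_q)_{w_l}\to H^*(G;\mathbf F_q)_w$$
is bijective in degrees at most $\delta$.

Take $\alpha_0=x$, and $\alpha_l=y^{w_l}$ for $l>0$. The $Q_i$ are derivations, and $Q_iQ_j$ vanishes on degree one classes. Therefore
$$Q_{m-1}\cdots Q_0(\alpha_0\cdots\alpha_{m-1})=\sum_{\sigma}\pm\prod_lQ_{\sigma(l)}\alpha_l,$$
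where $\sigma$ runs over the permutations of $\{0,\dots,m-1\}$.

Each $Q_i\alpha_l$ is nonzero, as one sees by restricting to the elementary abelian subgroup $\{(x,0,0,0)\}$ or $\{(0,y,0,0)\}$. The summands have total degree $\delta$ and come from distinct multidegrees of the tensor product. So the sum is nonzero. Finally, $\alpha_0\cdots\alpha_{m-1}$ is an $\mathbf F_q$-linear combination of mixed classes. ∎

*Proof of 1.5.* Regard the class of Lemma 7.2 as a map $\theta:BG\to K(\mathbf Z/p,m)$, and let $\iota$ be the fundamental class. The class $Q_{m-1}\cdots Q_0\iota$ is the reduction of some $\xi\in BP^\delta(K(\mathbf Z/p,m))$, by [22]. Thus $\theta^*\xi$ is nonzero in $P(h)^*(BG)$. By Lemma 2.3 it is nonzero in $(E_n/I_h)^*(BG)$ for all large $n$.

We compute its image under the character map (2.1) with $j=h$. At a homomorphism $\alpha$, we must pull back along $\Lambda\times C_G(\operatorname{im}\alpha)\to G$. There are two cases.

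If $\operatorname{im}\alpha$ contains some $\gamma\notin Z$, this homomorphism lands in $C_G(\gamma)$. So the pullback is zero by Lemma 7.1.

If $\operatorname{im}\alpha\le Z$, the pullback is $1\otimes\theta^*\xi$, because $\theta$ is inflated from $G/Z$. The space $K(\mathbf Z/p,m)$ is $K(h)$-acyclic since $m>h$, by [19] and [10, Appendix]. So $\xi$ vanishes in $L_{K(h)}E_n$-cohomology, and this component is also zero.

Thus $\theta^*\xi$ gives a nonzero $u_h$-power torsion element of $(E_n/I_h)^*(BG)$. This module is therefore not free. By Proposition 2.1 and Lemma 2.2, the formula of 1.1(b) fails as well. ∎

## 8. *Final remarks*

The dependence on the dimension in Theorem 1.2 is close to optimal. Let $G$ be trivial, and let $X$ be the complex manifold $(S^{2m-1}/C)\times S^1$. The Gysin sequence gives $b_n^0(X)=b_n^1(X)=2\min(m,p^n)$. So the conclusion of the theorem holds exactly when $p^h\ge m$, while our hypothesis is $p^h>m+2h+3$.

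We do not know whether the bound in Theorem 1.1 has to grow linearly with $k$. The groups of Section 7 are too large to decide this.

Some restriction on the height is also needed in Theorem 1.4. For $d=3$ and $p=3$ or $5$, $\overline K_1(V)$ is a permutation module and $\overline K_2(V)$ is not [15]. For $d=3$ and $p=2$, the computations of [15] show that $\overline K_n(V)$ is a permutation module for a Sylow 2-subgroup of $GL(V)$ when $n\le4$. Theorem 1.4 extends this to every $n$.
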